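\documentclass[11pt]{amsart}
\usepackage{amssymb,geometry,mathtools}

\newtheorem{theo}{Theorem}
\newtheorem{exttheo}{Theorem}
\renewcommand{\theexttheo}{\Alph{exttheo}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\MMM}{\mathcal{M}}
\newcommand{\ZZZ}{\mathcal{Z}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\negl}{O(\Lambda^{-\infty})}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Asymptotic stability on hyperbolic space]{Asymptotic stability of ground states for the mass-subcritical NLS on the hyperbolic space}
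\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider radial solutions of the focusing pure power Schr\"odinger equation on the three-dimensional hyperbolic space. For all mass-subcritical exponents outside a countable set, we prove that every ground state satisfying the Vakhitov--Kolokolov condition is asymptotically stable. We deduce soliton resolution near the minimal energy. No assumption is made on internal modes or resonances, and no Fermi golden rule is needed. The main step is a rigidity theorem: a nonradiative solution that stays close to a ground state is a standing wave. We show that any other such solution would vanish at a distant point, where the lack of smoothness of the nonlinearity forces it to radiate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On the hyperbolic space, finite energy solutions of defocusing energy-subcritical Schr\"odinger equations scatter, however small the power of the nonlinearity \cite{BCS,IS}. The large data theory of the focusing equation was started by Banica and Duyckaerts \cite{BD}. In dimensions two and three, for mass-critical and supercritical powers, they found the threshold between scattering and blow-up for radial solutions. For mass-subcritical powers they showed that stable solitary waves change the picture. There is still a minimal nonscattering solution with compact trajectory, but they could not decide whether it is a standing wave. The soliton resolution conjecture predicts that every radial solution behaves for large times like a standing wave plus a free wave.

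We prove this prediction near the stable ground states of
\begin{equation}\label{NLS}
i\partial_tu+\Delta_{\HH^3}u+|u|^{p-1}u=0,\qquad u(0)=u_0\in H^1_{rad}(\HH^3),\qquad 1<p<\tfrac73 .
\end{equation}
This is the whole mass-subcritical range. Solutions are global and bounded in $H^1$. They conserve the mass $\|u\|_{L^2}^2$ and the energy
$$E(u)=\frac12\|u\|_{\HHH}^2-\frac1{p+1}\|u\|_{L^{p+1}}^{p+1},\qquad \|u\|_{\HHH}^2=\|\nabla u\|_{L^2}^2-\|u\|_{L^2}^2 ,$$
which we measure from the bottom of the spectrum. The norm of $\HHH$ controls the $L^a$ norms for $2<a\le6$, and the $H^1$ norm on bounded sets.

Standing waves $e^{-i\lambda t}Q_\lambda$ are obtained from the equation
\begin{equation}\label{ell}
-\Delta Q_\lambda-\lambda Q_\lambda=Q_\lambda^p .
\end{equation}
We will use the following known facts.

\begin{exttheo}\label{T:known}
Let $1<p<7/3$.
\begin{enumerate}
\item \cite{MS,GS} For each $\lambda<1$, equation \eqref{ell} has a unique positive radial solution $Q_\lambda\in H^1$. It is decreasing, it minimizes $(\|\nabla f\|^2_{L^2}-\lambda\|f\|^2_{L^2})/\|f\|^2_{L^{p+1}}$, and $-\Delta-\lambda-pQ_\lambda^{p-1}$ has no kernel in $H^1_{rad}$.
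\item \cite{GG} The function $\MMM(\lambda)=\|Q_\lambda\|_{L^2}^2$ is $C^1$, and $\MMM'(\lambda)<0$ if $-\lambda$ is large.
\item \cite[\S2.3]{BD}, see also \cite{ChM}. There is $\alpha_0>0$ such that, for $\alpha>\alpha_0$, every radial minimizing sequence for
$$e(\alpha)=\inf\{E(f):\|f\|_{L^2}=\alpha\}$$
has a subsequence converging in $H^1$ to a minimizer of the form $e^{i\theta}Q_\lambda$.
\end{enumerate}
\end{exttheo}

The inequality $\MMM'(\lambda)<0$ is the Vakhitov--Kolokolov condition. By \cite{We,GSS} it implies that $Q_\lambda$ is orbitally stable in $H^1_{rad}$. Our first result is that it also implies asymptotic stability. Throughout the article, $\ZZZ$ is the \emph{countable} subset of $(1,7/3)$ defined in \S\ref{SS:Z}.

\begin{theo}[Asymptotic stability]\label{T:stab}
Let $p\in(1,7/3)\setminus\ZZZ$ and $\MMM'(\lambda_0)<0$. If $u_0$ is radial and $\|u_0-Q_{\lambda_0}\|_{H^1}$ is small enough, then there exist $\lambda_+<1$, $u_+\in H^1_{rad}$ and a real $C^1$ function $\theta$, with $\theta'(t)\to-\lambda_+$, such that
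\begin{equation}\label{resolution}
\lim_{t\to+\infty}\big\|u(t)-e^{i\theta(t)}Q_{\lambda_+}-e^{it\Delta}u_+\big\|_{\HHH}=0 .
\end{equation}
Moreover $\lambda_+\to\lambda_0$ as $u_0\to Q_{\lambda_0}$.
\end{theo}

\begin{theo}[Soliton resolution near the minimal energy]\label{T:res}
Let $p\in(1,7/3)\setminus\ZZZ$. For almost every $\alpha>\alpha_0$, and for every large $\alpha$, there is $\eta>0$ such that every radial solution with
$$\big|\|u_0\|_{L^2}-\alpha\big|<\eta,\qquad E(u_0)<e(\alpha)+\eta$$
satisfies \eqref{resolution} for some $\lambda_+$, $u_+$ and $\theta$.
\end{theo}

Both follow from a rigidity theorem. We call a solution \emph{nonradiative} if $e^{-it\Delta}u(t)\rightharpoonup0$ as $t\to+\infty$ and as $t\to-\infty$. Every solution with precompact trajectory in $H^1$ is nonradiative. This includes time-periodic and quasi-periodic solutions, and the critical element of \cite{BD}.

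\begin{theo}[Rigidity]\label{T:rigid}
Let $p\in(1,7/3)\setminus\ZZZ$ and $\MMM'(\lambda_0)\neq0$. There is $\delta_0>0$ such that every radial nonradiative solution with
$$\sup_{t\in\RR}\,\inf_{\theta\in\RR}\|u(t)-e^{i\theta}Q_{\lambda_0}\|_{H^1}\le\delta_0$$
is of the form $e^{i(\theta_0-\lambda t)}Q_\lambda$.
\end{theo}

We compare these statements with the Euclidean theory. The main obstacle to asymptotic stability is the presence of internal modes, that is, of localized time-periodic solutions of the linearized equation. Since the works of Sigal \cite{Si}, Buslaev and Perelman \cite{BP}, and Soffer and Weinstein \cite{SW}, their damping is derived from a nonvanishing condition called the Fermi golden rule. The general theorem of Cuccagna \cite{Cu} assumes a condition of this type, a smooth nonlinearity, and several spectral properties. Unconditional results are known for particular one-dimensional equations, such as the cubic equation \cite{CP}, small solitons of the cubic-quintic equation \cite{Ma}, and powers close to $3$ \cite{CM}.

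To our knowledge, there is no result on any $\RR^n$ that covers almost every subcritical power, and there is no previous result for the ground states of NLS on the hyperbolic space. For Schr\"odinger maps on the hyperbolic plane, see \cite{LLOS}. In Theorem \ref{T:stab} the linearized operator may have any number of internal modes, in any resonance relation, as well as threshold resonances.

\begin{rema}
The results have the following limitations. They concern radial solutions in dimension three, away from the critical points of $\MMM$. In particular they do not identify the critical element of \cite{BD}. The set $\ZZZ$ consists of the rational exponents and of the zeros of a sequence of explicit analytic functions, and we have not located these zeros. Finally, we obtain no rate in \eqref{resolution}, and we do not claim that the remainder tends to zero in $L^2$.
\end{rema}

We now describe the proof. Deducing asymptotic stability from a Liouville theorem is the strategy of Martel and Merle \cite{MM}. The compactness step uses the double Duhamel argument, as in \cite{Ta}. We study the limit solutions through their spectrum in time, an idea used in \cite{KK} for point nonlinearities. The proof of Theorem \ref{T:rigid} has three parts.
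\begin{enumerate}
\item Apart from the trivial modes, every solution of the linearized equation that is bounded in time decays in space \emph{more slowly} than the ground state. This is related to the absence of embedded eigenvalues, studied in Euclidean space in \cite{CGP,LY,Ki}. We use a comparison argument for a fourth order equation, in the spirit of \cite{LN}.
\item A nontrivial perturbation therefore overtakes the tail of the ground state at some large radius. Their interference creates a zero of the solution. Near this zero, the solution is exponentially close to an entire solution of the free equation.
\item The function $|u|^{p-1}u$ is singular at the zero. It emits waves of high frequency $\Lambda$ whose amplitude is at least a negative power of $\Lambda$. For a suitable frequency, nothing else can cancel these waves, so the solution radiates.
\end{enumerate}
The lack of smoothness of the nonlinearity, which obstructs normal form methods, is thus what replaces the Fermi golden rule. The geometry enters through the factor $(\sinh r)^{1-p}$ in \eqref{eq:v} below, which localizes the nonlinearity exponentially for every $p>1$.

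Section \ref{S:prelim} contains preliminaries. Sections \ref{S:lin} and \ref{S:tail} carry out the first two parts. Sections \ref{S:emit} and \ref{S:rigid} carry out the third and complete the proof of Theorem \ref{T:rigid}. Theorems \ref{T:stab} and \ref{T:res} are proved in Section \ref{S:conv}.

\section{Preliminaries}\label{S:prelim}

\subsection{Notation and reduction to the half-line}
We fix a smooth even function $\chi$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We put
$$\gamma=\frac{p-1}2\in\Big(0,\frac23\Big),\qquad N(w)=|w|^{p-1}w,\qquad W(r)=(1+r^{-\gamma})e^{-2\gamma r}.$$
Let $r$ be the distance to the origin. The substitution $v=e^{it}(\sinh r)\,u$ turns \eqref{NLS} into
\begin{equation}\label{eq:v}
iv_t+v_{rr}+F(v)=0,\qquad v(t,0)=0,\qquad F(v)=(\sinh r)^{-2\gamma}N(v).
\end{equation}
It identifies $H^1_{rad}(\HH^3)$ with $H^1_0(0,\infty)$, and $\|u\|_\HHH^2=4\pi\|v_r\|_{L^2}^2$. We write $E(v)$ for $E(u)/4\pi$. Functions of $r$ are extended as odd functions when this is convenient.

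On bounded subsets of $H^1_0$ we have $|v|\lesssim\min(1,\sqrt r)$. For functions with this bound,
\begin{equation}\label{Lip}
|F(v)-F(w)|\lesssim W|v-w| .
\end{equation}
The kernel of the Dirichlet propagator $S(t)=e^{it\partial_r^2}$ is explicit and satisfies
\begin{equation}\label{kernel}
|S(t)(r,s)|\lesssim|t|^{-1/2}\min\big(1,rs/|t|\big).
\end{equation}
Since $W\in L^1$, these two bounds and Gronwall's lemma in $L^\infty$ give uniqueness for \eqref{eq:v} in $L^\infty_tH^1_0$. So every solution in this class is a strong solution and conserves $E$.

\subsection{Ground states}
Put $\omega=1-\lambda>0$, $k=\sqrt\omega$, $q=q_\omega=(\sinh r)Q_\lambda$ and $V=Q_\lambda^{p-1}$. Then $e^{i\omega t}q$ solves \eqref{eq:v}. We have $Q_\lambda'<0$ for $r>0$. The function $V$ is smooth and even, and it is $O(e^{-2\gamma r})$ together with its derivatives. The equation $q''=(\omega-V)q$ gives, locally uniformly in $\omega$,
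\begin{equation}\label{q-asymp}
q\approx\min(r,1)e^{-kr},\qquad q=Ae^{-kr}\big(1+O(e^{-2\gamma r})\big),\qquad A\approx1 .
\end{equation}
Let
$$L_-=-\partial_r^2+\omega-V,\qquad L_+=-\partial_r^2+\omega-pV,$$
with Dirichlet condition. Then $L_-q=0$. By Theorem \ref{T:known}, $L_+$ has exactly one negative eigenvalue and no kernel. Hence $\omega\mapsto q_\omega$ is $C^1$ with values in $H^1_0$, and
\begin{equation}\label{dE}
L_+\partial_\omega q=-q,\qquad \frac{d}{d\omega}E(q_\omega)=-\omega\int_0^\infty q\,\partial_\omega q\,dr .
\end{equation}
We call $\omega$ \emph{regular} if the last integral is nonzero, that is, if $\MMM'(1-\omega)\ne0$.

\subsection{Nonradiative solutions of the linear equation}
Let $D=-i\partial_t$, with dual variable $\tau$. Let $\AAA$ be the algebra of Fourier transforms of $L^1(\RR_t)$. If $a\in\AAA$, then $a(D)$ acts on $L^\infty(\RR_t)$ with norm at most $\|a\|_\AAA$. We write $a$ for $a(D)$, and $f(s)$ for $f(\cdot,s)$. Define
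$$\mu=\sqrt\tau\quad(\tau\ge0),\qquad \mu=i\xi,\quad\xi=\sqrt{-\tau}\quad(\tau<0),$$
and
\begin{equation}\label{G}
G(r,s)=\frac{\sinh(\mu\min(r,s))}{\mu}\,e^{-\mu\max(r,s)}
=\frac{\sinh\mu s}{\mu}\,e^{-\mu r}-\mathbf 1_{s>r}\frac{\sinh\mu(s-r)}{\mu}.
\end{equation}
We say that $z\in L^\infty(\RR,H^1_0)$ is nonradiative if $S(-t)z(t)\rightharpoonup0$ as $t\to\pm\infty$.

\begin{lemma}\label{L:rep}
Let $z$ be nonradiative and solve $iz_t+z_{rr}+f=0$, where $e^{cr}\sup_t|f|\in L^2$ for some $c>0$. Then
\begin{equation}\label{rep}
z(r)=\int_0^\infty G(r,s)f(s)\,ds,\qquad\|G(r,s)\|_\AAA\lesssim\sqrt{rs}.
\end{equation}
If $a\in C_c^\infty((-\infty,0))$, then
\begin{equation}\label{NR}
\int_0^\infty a\sin(\xi s)f(s)\,ds=0,\qquad az(r)=-\int_r^\infty a\,\frac{\sin\xi(s-r)}{\xi}f(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Letting the initial time tend to $\pm\infty$ in Duhamel's formula gives
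\begin{equation}\label{Duhamel}
z(t)=-i\int_t^{\infty}S(t-t')f(t')\,dt'=i\int_{-\infty}^tS(t-t')f(t')\,dt' .
\end{equation}
By \eqref{kernel}, the two time kernels have $L^1$ norm $O(\sqrt{rs})$. Their Fourier transforms are the two boundary values $G$ and $\overline G$ of the kernel of $(\tau-\partial_r^2)^{-1}$. This proves \eqref{rep}, and the same formula with $\overline G$.

For $\tau<0$ we have $G-\overline G=-2i\xi^{-1}\sin(\xi r)\sin(\xi s)$. Subtract the two formulas, apply $a$, and differentiate at $r=0$. This gives the first identity in \eqref{NR}. The second follows from it and \eqref{G}.
\end{proof}

Given $0<\kappa_1<\kappa_2$, we use a smooth partition $1=\chi_-+\chi_0+\chi_+$ of the $\tau$-axis, with supports contained in $(-\infty,-1)$, $(-2,\kappa_2^2)$ and $(\kappa_1^2,\infty)$ respectively.

\begin{lemma}\label{L:mult}
We have $\chi_0\mu\in\AAA$. For $r,s\ge0$ and $\Omega\ge1$,
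\begin{gather}
\label{M1}\|(1-\chi(\tau/\Omega))G(r,s)\|_\AAA\lesssim\Omega^{-1/4}\la r+s\ra^{1/2},\\
\label{M2}\|\chi_+G(r,s)\|_\AAA\lesssim e^{-\kappa_1|r-s|},\qquad
\|\chi_-\xi^{-1}\sin\xi s\|_\AAA+\|\chi_0e^{-\mu s}\|_\AAA\lesssim\la s\ra^{1/2},\\
\label{M3}\|\chi_0e^{\mu s}\|_\AAA+\|\chi_0\mu^{-1}\sinh\mu s\|_\AAA\lesssim e^{\kappa_2s}.
\end{gather}
Here $\chi_0$ may be replaced by any function in $C_c^\infty((-2,\kappa_2^2))$.
\end{lemma}

\begin{proof}
We use $\|a\|_\AAA\lesssim\|a\|_{L^2}^{1/2}\|a'\|_{L^2}^{1/2}$. It shows that a smooth dyadic piece of $e^{\pm\mu s}$, located where $|\mu|\approx m$, has norm at most $C\la ms\ra^{1/2}\sup|e^{\pm\mu s}|$. The supremum is over the support of the piece. A factor $\mu^{\pm1}$ contributes $m^{\pm1}$. On $|\mu|\lesssim\la s\ra^{-1}$ we first subtract the value of the symbol at $\tau=0$, which gains a factor $ms$. Summing the pieces gives the bounds.
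\end{proof}

Let $\Pi_K$, $K=1,2,4,\dots$, be an inhomogeneous Littlewood--Paley decomposition in $r$. For odd $f$, put $\|f\|_{(\alpha)}=\|\la r\ra^6f\|_{H^\alpha(\RR)}$.

\begin{lemma}\label{L:DD}
For $\alpha\in\{0,\frac14\}$,
\begin{equation}\label{DD}
\big|\la\Pi_KS(t)f_1,f_2\ra_{\dot H^1}\big|\lesssim K^{2-2\alpha}(1+K|t|)^{-5/2}\|f_1\|_{(\alpha)}\|f_2\|_{(\alpha)} .
\end{equation}
Moreover $\|F(v)\|_{(1/4)}$ is bounded on bounded subsets of $H^1_0$.
\end{lemma}

\begin{proof}
Up to a constant, the scalar product is $\int e^{-it\xi^2}\xi^2\Pi_K(\xi)\hat f_1\overline{\hat f_2}\,d\xi$. For $K\ge2$, integrate by parts three times. For $K=1$ the amplitude is $C^5$ and vanishes to fourth order at $0$, since $f_1$ and $f_2$ are odd. For $|t|\ge1$ we estimate the region $|\xi|\le|t|^{-1/2}$ directly, and integrate by parts three times elsewhere.

For the last statement, cut $F(v)$ smoothly at $r\approx1/K$. The inner part is $O(K^{\gamma-1})$ in $L^2$. By Hardy's inequality the outer part is $O(K^\gamma)$ in weighted $H^1$. Thus $\|\Pi_K\la r\ra^6F(v)\|_{L^2}\lesssim K^{\gamma-1}\le K^{-1/3}$.
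\end{proof}

\section{The linearized equation}\label{S:lin}

In this section we prove that nontrivial solutions of the linearized equation decay more slowly than $q$.

\begin{prop}\label{P:lin}
Let $\omega$ be regular. Let $x,y$ be real continuous functions on $\RR^2$, odd in $r$, and let $\vartheta\in L^\infty(\RR)$. Assume that
\begin{equation}\label{lin}
x_t=L_-y,\qquad y_t=-L_+x-\vartheta(t)q,\qquad\int_0^\infty xq\,dr=\int_0^\infty yq\,dr=0 .
\end{equation}
If $e^{\kappa|r|}(|x|+|y|)$ is bounded on $\RR^2$ for every $\kappa<k$, then $x=y=0$.
\end{prop}

We need two lemmas on ordinary differential equations.

\begin{lemma}\label{L:Xi}
Let $r_1\ge0$, and let $\Xi$ solve $L_+\Xi=-q$ with $\Xi(r_1)=\Xi'(r_1)=0$. Then $\Xi>0$ on $(r_1,\infty)$.
\end{lemma}

\begin{proof}
Fix $r>r_1$, and let $Y$ solve $L_+Y=0$, $Y(r)=0$, $Y'(r)=-1$. By Green's formula, $\Xi(r)=\int_{r_1}^rYq$. The function $Y$ has at most one zero in $(0,r)$. Otherwise the quadratic form of $L_+$ would vanish on a two-dimensional subspace of $H^1_0$. If $Y$ has no such zero, we are done. So assume that $Y<0$ on $(0,s_0)$ and $Y>0$ on $(s_0,r)$. It suffices to prove $\int_0^rYq>0$.

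For radial functions on $\HH^3$ one has
$$\Delta(\varphi Q')=\varphi(\Delta Q)'+2\varphi'\Delta Q+(\varphi'-2\varphi\coth r)'Q' .$$
Take $Q=Q_\lambda$ and $\varphi=\frac12(1-e^{-2r})$, for which $\varphi'-2\varphi\coth r=-1$. Then $Z=-\varphi Q_\lambda'\sinh r$ satisfies
$$L_+Z=-gq,\qquad g=2e^{-2r}(V+\lambda),\qquad Z(0)=Z'(0)=0,\qquad Z>0\text{ on }(0,\infty).$$
Green's formula gives
$$\int_0^rYgq=Z(r)>0,\qquad\int_{s_0}^rYgq=Z(r)+Y'(s_0)Z(s_0)>0 .$$
Since $V$ is decreasing, the second inequality implies $g(s_0)>0$. It follows that $g\ge g(s_0)$ on $(0,s_0)$ and $g\le g(s_0)$ on $(s_0,\infty)$. Therefore $g(s_0)\int_0^rYq\ge\int_0^rYgq>0$.
\end{proof}

\begin{lemma}\label{L:fast}
Let $\nu\in\RR\setminus\{0\}$ and $\re\sqrt{\omega-|\nu|}<\kappa<k$. Every odd solution of $L_-L_+X=\nu^2X$ with $X=O(e^{-\kappa r})$ as $r\to+\infty$ is zero.
\end{lemma}

\begin{proof}
We may take $X$ real. The equation is an exponentially small perturbation of $(\omega-\partial_r^2)^2X=\nu^2X$, whose characteristic roots are $\pm\sqrt{\omega\pm\nu}$. The only root with real part at most $-\kappa$ is $-k_+=-\sqrt{\omega+|\nu|}$. So if $X\ne0$, then $X\sim ce^{-k_+r}$ with $c\neq0$, and its derivatives are $O(e^{-k_+r})$ (see \cite{CoL}). Assume $c>0$.

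Put $\psi=L_+X$ and $I(r)=\int_r^\infty qX$. Integrating $qL_-\psi=\nu^2qX$ gives
$$q\psi'-q'\psi=\nu^2I .$$
Hence $I(0)=0$, while $I>0$ for large $r$. Let $r_1\ge0$ be the largest zero of $I$. On $(r_1,\infty)$ the quotient $\psi/q$ increases, and it tends to $0$ since $k_+>k$. So $\psi<0$ there.

Let $\Xi$ be given by Lemma \ref{L:Xi}. Both $\Xi$ and $\Xi'$ are $O(e^{kr})$, so we may integrate by parts:
$$0>\int_{r_1}^\infty\Xi\,L_+X=\int_{r_1}^\infty X\,L_+\Xi=-I(r_1)=0 .$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:lin}]
We have $L_-L_+x=D^2x$. Suppose that the spectrum of $x$ in time contains some $\nu\ne0$, and fix $\kappa$ as in Lemma \ref{L:fast}. The functions $x_j=\chi(j(D-\nu))x$ are nonzero. After normalizing them and translating in time, we may assume that
$$\sup_{t,\,r\ge0}e^{\kappa r}|x_j|=1,\qquad e^{\kappa r_j}|x_j(0,r_j)|\ge\tfrac12$$
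for some $r_j\ge0$. By Bernstein's inequality, $(L_-L_+-\nu^2)x_j=O(e^{-\kappa r}/j)$.

If $(r_j)$ is bounded, a subsequence of $x_j(0,\cdot)$ converges to a function that contradicts Lemma \ref{L:fast}. Otherwise a subsequence of $e^{\kappa r_j}x_j(0,r_j+\cdot)$ converges to a nonzero solution of $(\omega-\partial_r^2)^2X=\nu^2X$ with $|X|\le e^{-\kappa r}$ on the whole line. This is impossible, since no characteristic root has real part $-\kappa$.

Thus $x$ does not depend on $t$. Then $L_-y=0$, so $y$ is a multiple of $q$, and $y=0$ by orthogonality. Finally $x=\vartheta\,\partial_\omega q$ by \eqref{dE}, and $x=0$ because $\omega$ is regular.
\end{proof}

\section{The tail of a nonradiative solution}\label{S:tail}

\subsection{Setting}
We begin the proof of Theorem \ref{T:rigid}, which is by contradiction. Let $\omega_0$ be regular and $k_0=\sqrt{\omega_0}$. Assume that $v_j$ are nonradiative solutions of \eqref{eq:v}, none of the form $e^{i(\theta_0+\omega t)}q_\omega$, such that
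$$\sup_t\inf_\theta\|v_j(t)-e^{i\theta}q_{\omega_0}\|_{H^1}\longrightarrow0 .$$
By \eqref{dE}, there are $\omega_j\to\omega_0$ with $E(v_j)=E(q_{\omega_j})$.

Until the end of Section \ref{S:rigid} we take $j$ large, extract subsequences freely, and usually omit the index $j$. The positive constants $c$, $C$ and all implicit constants are independent of $j$.

Let $\theta(t)$ be a continuous argument of $\int v(t)q\,dr$, and set
$$z=v-e^{i\theta}q,\qquad h(r)=\sup_t|z(t,r)|,\qquad\eps=\sup_r\frac{h(r)}{\la r\ra}.$$
Then $h$ is continuous, $\eps>0$ and $\eps\to0$. The identity
\begin{equation}\label{theta}
\frac d{dt}\int vq=i\omega\int vq+i\int\Big(\big(F(v)-F(e^{i\theta}q)\big)q-zF(q)\Big)
\end{equation}
shows that $|\theta'-\omega|\lesssim\eps$. The function $z$ is nonradiative and solves $iz_t+z_{rr}+f=0$, where
\begin{equation}\label{f}
f=F(v)-F(e^{i\theta}q)-(\theta'-\omega)e^{i\theta}q,\qquad|f|\lesssim Wh+\eps e^{-kr}.
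\end{equation}
By \eqref{rep},
\begin{equation}\label{sqrt}
h(r)\lesssim\eps\sqrt r .
\end{equation}

The aim of this section is the following description of $v$.

\begin{prop}\label{P:tail}
After a translation in time, there exist radii $R=R_j\to\infty$, entire solutions $\phi=\phi_j$ of $i\phi_t+\phi_{\rho\rho}=0$, a constant $\rho_0>0$ and integers $n_0,J_0$ with the following properties.
\begin{enumerate}
\item\label{i1} We have $\eps\lesssim e^{-cR}$, and $h(r)\lesssim e^{-kr-c(R-r)}$ for $r\le R$. For all $t\in\RR$ and $\rho\ge0$, $|v(t,R+\rho)|\lesssim e^{-kR}\la\rho\ra$.
\item\label{i2} For $|t|\le4$ and $|\rho|\le R/2$,
$$|e^{kR}v(t,R+\rho)-\phi(t,\rho)|\lesssim e^{-cR+C|\rho|}.$$
\item\label{i3} We have $|\phi|\lesssim e^{C(|\im t|+|\rho|)}$ on $\CC^2$, and $|\phi|\approx e^{-k\rho}$ for $t\in\RR$ and $\rho\le-\rho_0$.
\item\label{i4} We have $\phi(0,0)=0$ and $|\partial_\rho^{n_0}\phi(0,0)|\gtrsim1$. For every $\ell\in(0,c]$ there is $t\in[-\ell,\ell]$ such that all zeros of $\phi(t,\cdot)$ in the disc $|\rho|\le c$ satisfy $|\im\rho|\gtrsim\ell^{J_0}$.
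\end{enumerate}
\end{prop}

\subsection{Slow decay of the perturbation}

\begin{lemma}\label{L:slow}
There is $\kappa_*\in(0,k_0)$ such that
$$\sup_{r\ge1}\Big(e^{\kappa_*r}\liminf_{j\to\infty}\frac{h(r)}\eps\Big)=\infty .$$
\end{lemma}

\begin{proof}
We have $\|f(t)\|_{(0)}\lesssim\eps$ by \eqref{f} and \eqref{sqrt}, and $\|f(t)\|_{(1/4)}\lesssim1$ by Lemma \ref{L:DD}. Pairing the two formulas \eqref{Duhamel} and using \eqref{DD}, we get
$$\|z_r(t)\|_{L^2}^2\lesssim\sum_K\min(\eps^2,K^{-1/2})=o(\eps).$$
Therefore
$$0=E(v)-E(q)=-\omega\re\int e^{-i\theta}zq\,dr+o(\eps).$$
The imaginary part of this integral vanishes by the choice of $\theta$.

Choose $(t_j,r_j)$ with $|z(t_j,r_j)|\ge\eps\la r_j\ra/2$. By \eqref{sqrt}, $(r_j)$ is bounded. The kernel in \eqref{Duhamel} depends continuously on $(t,r)$ as an element of $L^1((1+s^{-\gamma})e^{-cs}\,dt'ds)$. Hence the functions $\eps^{-1}(e^{-i\theta}z)(t_j+t,r)$ are locally equicontinuous. They converge locally uniformly to a nonzero function $x+iy$, bounded by $\la r\ra$.

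By dominated convergence, $(x,y)$ satisfies \eqref{lin} for $\omega_0$, where $\vartheta$ is a weak-$*$ limit of $(\theta'(t_j+\cdot)-\omega)/\eps$. The lemma now follows from Proposition \ref{P:lin}.
\end{proof}

To carry this information to distances that grow with $j$, we use an approximate logarithmic convexity of $h$. For $R\ge1$ and $\alpha\in\RR$, put
$$w_\alpha(r)=e^{-\alpha\min(r,R)}\big(1+(r-R)_+\big).$$
Note that $w_\alpha$ is nonincreasing in $\alpha$, while $e^{\alpha R}w_\alpha$ is nondecreasing in $\alpha$.

\begin{lemma}\label{L:three}
The following bounds hold uniformly in $R\ge1$.
\begin{enumerate}
\item Let $0<\kappa_1<\kappa_2$. If $|f|\le(1+r^{-\gamma})e^{-cr}B_iw_{\kappa_i}$ for $i=1$ and for $i=2$, then
\begin{equation}\label{free}
\big\|z(r)-\chi_0e^{-\mu(r-R)}z(R)\big\|_{L^\infty_t}\lesssim B_1w_{\kappa_1}(r)+B_2w_{\kappa_2}(r).
\end{equation}
\item If $\alpha<k_0$ and $\beta>\max(\alpha,0)$, then
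\begin{equation}\label{three}
h(r)\le C_{\alpha,\beta}\big(\eps w_\alpha(r)+h(R)e^{\beta R}w_\beta(r)\big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{L:rep}, the function on the left of \eqref{free} equals
$$\int_0^\infty\Big(\chi_+G(r,s)-\mathbf 1_{s>r}\,\chi_-\frac{\sin\xi(s-r)}\xi+\chi_0G_R(r,s)\Big)f(s)\,ds,$$
where $G_R(r,s)=G(r,s)-e^{-\mu(r-R)}G(R,s)$. Explicitly,
$$G_R(r,s)=\begin{cases}0&\text{if }s\le\min(r,R),\\
-\mu^{-1}\sinh\big(\mu(\min(s,R)-r)\big)\,e^{-\mu(s-R)_+}&\text{if }r\le\min(s,R),\\
G(r-R,s-R)&\text{if }r,s\ge R.\end{cases}$$
By \eqref{M2}, the first two multipliers in the integral have norm at most $C\la s\ra^2w_{\kappa_1}(r)/w_{\kappa_1}(s)$. By \eqref{rep}, \eqref{M2} and \eqref{M3}, the third has norm at most $C\la s\ra^2w_{\kappa_2}(r)/w_{\kappa_2}(s)$. This gives \eqref{free}.

(2) For $\alpha<0$ the bound follows from $h\le\eps\la r\ra$. So it suffices to prove it for a given $\alpha\ge0$, assuming it for $\alpha-\gamma$ and all admissible $\beta$. Choose
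$$\alpha<\kappa_1<\kappa_2<\min(\beta,k_0,\alpha+\gamma).$$
Insert in \eqref{f} the bound \eqref{three} for the pair $(\alpha-\gamma,\kappa_1)$. Since $W$ decays like $e^{-2\gamma r}$,
$$|f|\lesssim(1+r^{-\gamma})e^{-cr}\big(\eps w_{\kappa_2}+h(R)e^{\kappa_1R}w_{\kappa_1}\big).$$
So \eqref{free} holds with $B_i=C(\eps+h(R)e^{\kappa_iR})$. By Lemma \ref{L:mult} we also have $|\chi_0e^{-\mu(r-R)}z(R)|\lesssim h(R)e^{\kappa_2R}w_{\kappa_2}(r)$. These two bounds imply \eqref{three}.
\end{proof}

\subsection{Proof of Proposition \ref{P:tail}}

\emph{Step 1. The radius $R$.} Fix $\beta_0\in(\kappa_*,k_0)$. By Lemma \ref{L:slow}, there is a fixed $r_1\geq1$ such that $h(r_1)\ge2C_{\kappa_*,\beta_0}\eps e^{-\kappa_*r_1}$. Then \eqref{three} gives
$$h(R)\gtrsim\eps e^{-\beta_0R}\qquad\text{for all }R\ge r_1 .$$
So $e^{kr}h(r)\to\infty$ as $r\to\infty$. From now on, $R$ is the first radius at which $h(R)=e^{-kR}$. We have $R\to\infty$ because $\eps\to0$, and $\eps\lesssim e^{-(k-\beta_0)R}$.

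Fix $\beta$ with $\max(\beta_0,k_0-\gamma)<\beta<k_0$. The bound \eqref{three} for the pair $(\beta_0,\beta)$ gives
\begin{equation}\label{hR}
h(r)\lesssim e^{-(k-\beta)R}w_\beta(r).
\end{equation}
This proves \eqref{i1}.

\smallskip
\emph{Step 2. The free solution.} Fix $\beta<\kappa_1<\kappa_2<k_0$. By \eqref{f} and \eqref{hR}, the bound \eqref{free} holds with $B_1=B_2=Ce^{-(k-\beta)R}$. Let $b=e^{kR}z(\cdot,R)$, so that $\|b\|_{L^\infty}=1$. Then
\begin{equation}\label{approx}
\big|e^{kR}z(t,R+\rho)-(\chi_0e^{-\mu\rho}b)(t)\big|\lesssim e^{-(\kappa_1-\beta)R+C|\rho|}.
\end{equation}
Translate time so that $|b(0)|\ge\frac12$, and define $\phi$ and $g$ by
$$\phi=Ae^{i\theta(0)}e^{i\omega t-k\rho}+\chi_0e^{-\mu\rho}b=Ae^{i\theta(0)}e^{i\omega t-k\rho}\big(1+g(t,\rho)\big).$$
Then $\phi$ is an entire solution of the free equation. By \eqref{approx}, \eqref{q-asymp} and $|\theta'-\omega|\lesssim\eps$, the bound in \eqref{i2} holds for $|t|\le R$ and $|\rho|\le R-1$.

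By Lemma \ref{L:mult} and \eqref{approx}, $g$ has the following properties.
\begin{itemize}
\item We have $|g|\lesssim e^{C(|\im t|+|\rho|)}$ on $\CC^2$, and $|g(0,0)|\gtrsim1$.
\item The spectrum of $g(\cdot,\rho)$ lies in $[-C,-c]$, because $\kappa_2<k_0$.
\item For real $\rho'\le\rho$, $g(\cdot,\rho')$ is the convolution of $g(\cdot,\rho)$ with a kernel of $L^1$ norm $O(e^{-c(\rho-\rho')})$. This kernel converges in $L^1$ as $j\to\infty$.
\end{itemize}
They pass to the locally uniform limits $g_\infty$ and $\phi_\infty$. By the second property, for real $\rho$,
\begin{equation}\label{PW}
|g(t,\rho)|\le e^{c\im t}\|g(\cdot,\rho)\|_{L^\infty(\RR)}\qquad\text{if }\im t\le0 .
\end{equation}
By the third, there is $\rho_0$ such that
\begin{equation}\label{left}
|g|\le\tfrac12\qquad\text{if }\im t\le0\text{ and }\rho\le-\rho_0 .
\end{equation}
This gives \eqref{i3}. The third property also gives $\|g_\infty(\cdot,\rho)\|_{L^\infty(\RR)}\gtrsim e^{c\rho}$ for $\rho\ge0$.

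\smallskip
\emph{Step 3. For large $\rho$, the function $1+g_\infty(\cdot,\rho)$ has a zero in $\im t<0$.} Suppose not, and write $y=-\im t$. The function $U=\log|1+g_\infty(\cdot,\rho)|$ is harmonic in $y>0$. By \eqref{PW}, $U\le C\rho$ there, and $|U|\le1$ for $y\ge C\rho$. Harnack's inequality for $C\rho-U$ gives $|U|\lesssim\rho^2$ for $y\ge1$. Hence $|\partial_t\log(1+g_\infty)|\lesssim\rho^2$ for $y\ge2$.

By \eqref{PW}, the function $e^{ict}\partial_t\log(1+g_\infty)$ is bounded in $y\ge2$. By the maximum principle it is $O(\rho^2)$ there. Integrating from $y=\infty$, we obtain $|\log(1+g_\infty)|\lesssim\rho^2e^{-cy}$. Thus $|g_\infty|\le1$ on the line $y=C\log\rho$. Since the spectrum is bounded, this implies $\|g_\infty(\cdot,\rho)\|_{L^\infty(\RR)}\le\rho^C$, which contradicts Step 2.

\smallskip
\emph{Step 4. A real zero.} We first record a continuation principle. Let $\mathcal G$ be the closure of the set of all real time translates of the $g_j$. It is compact for locally uniform convergence. By \eqref{PW}, $1+g(\cdot,\rho)\not\equiv0$ for $g\in\mathcal G$ and $\rho\in\RR$. So for each $B$ there is $\eta>0$ with the following property. If $g\in\mathcal G$, $|\im t|\le B$ and $\rho\in[-B,B]$, there is a circle centered at $t$, of radius at most $1$, on which $1+g(\cdot,\rho')$ does not vanish for $|\rho'-\rho|\le2\eta$.

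In the corresponding bidisc, any complex analytic curve $\Sigma\subset\{1+g=0\}$ is the zero set of a Weierstrass polynomial in $t$. So if $(t,\rho)\in\Sigma$, there is a continuous path $(t(\rho'),\rho')$ in $\Sigma$, for $\rho-\eta\le\rho'\le\rho$, with $t(\rho)=t$ and $|t(\rho')-t|\le1$.

By Step 3 and Hurwitz's theorem, $1+g_j$ has a zero in a fixed bounded set, with $\im t<0$ and $\rho$ real. Continue it as $\rho$ decreases. By \eqref{PW}, $\im t$ stays bounded below. By \eqref{left}, the path must meet $\im t=0$ before $\rho$ reaches $-\rho_0$, hence after a bounded number of steps. We obtain real zeros $(t_j,\rho_j)$ of $\phi_j$, which converge to a real zero $(t_*,\rho_*)$ of $\phi_\infty$.

\smallskip
\emph{Step 5. The zero has finite type.} For an entire function $\phi$, put $\phi^*(t,\rho)=\overline{\phi(\bar t,\bar\rho)}$. We claim that $(t_*,\rho_*)$ is isolated in $\{\phi_\infty=\phi_\infty^*=0\}\subset\CC^2$. Otherwise it lies on a curve $\Sigma$ contained in this set. For $-\rho_0\le\rho\le\rho_*$, \eqref{PW} bounds $|\im t|$ on $\Sigma$. So we can continue the zero inside $\Sigma$ down to $\rho=-\rho_0$. There, \eqref{left} gives both $\im t>0$ and $\im t<0$, a contradiction.

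We have $\phi_\infty(t_*,\cdot)\not\equiv0$, since otherwise the free equation would give $\phi_\infty=0$. Let $n_0$ be its order of vanishing at $\rho_*$. In a fixed bidisc around $(t_*,\rho_*)$, the zeros of $\phi_j(t,\cdot)$ are the roots of a Weierstrass polynomial of degree $n_0$. Let $\mathrm{Res}_j(t)$ be the resultant of this polynomial and the corresponding one for $\phi_j^*$.

Then $\mathrm{Res}_j\to\mathrm{Res}_\infty$, and $\mathrm{Res}_\infty\not\equiv0$ by the claim. If $J_0$ is its order of vanishing at $t_*$, it follows that
$$\sup_{t\in[t_j-\ell,\,t_j+\ell]}|\mathrm{Res}_j(t)|\gtrsim\ell^{J_0}\qquad(0<\ell\le c).$$
For real $t$, each root $\zeta$ contributes the factor $\zeta-\bar\zeta$ to the resultant, so $|\mathrm{Res}_j(t)|\lesssim|\im\zeta|$.

Finally we translate time by $t_j$, replace $R$ by $R+\rho_j$, and replace $\phi$ by $e^{k\rho_j}\phi(t_j+\cdot,\rho_j+\cdot)$. This gives \eqref{i4} and preserves the other properties, after increasing $\rho_0$. \qed

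\section{The radiation emitted by a zero}\label{S:emit}

This section concerns only the free solutions $\phi$ of Proposition \ref{P:tail}. For a compactly supported function $\Psi(t,\rho)$, we write
$$\widehat\Psi(\xi)=\iint e^{i\xi^2t-i\xi\rho}\,\Psi(t,\rho)\,dt\,d\rho .$$
This is the amplitude of the wave of frequency $\xi$ emitted by the source $\Psi$.

\subsection{The exceptional exponents}\label{SS:Z}
Define polynomials $H_n(t,\rho)$ by
\begin{equation}\label{gen}
e^{-iT^2t+iT\rho}=\sum_{n\ge0}\frac{(iT)^n}{n!}H_n(t,\rho).
\end{equation}
They solve the free equation, are monic of degree $n$ in $\rho$, and satisfy $H_n(T^2t,T\rho)=T^nH_n(t,\rho)$. Up to a factor, $H_n$ is the Hermite polynomial evaluated at $\rho/\sqrt{-2it}$. Hermite polynomials have real simple zeros. So $H_n$ for even $n$, and $H_n/\rho$ for odd $n$, do not vanish on $\RR^2\setminus\{0\}$.

\begin{lemma}\label{L:Rn}
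For $n\ge2$ and $p>0$, the limit
$$\mathcal R_n(p)=\lim_{T\to\infty}\iint\chi(t/T^2)\chi(\rho/T)\,|H_n|^{p-1}H_n\,e^{i(t-\rho)}\,dt\,d\rho$$
exists. It is an analytic function of $p$, and it is not identically zero.
\end{lemma}

\begin{proof}
Let $\Theta=-(2t\partial_t+\rho\partial_\rho)(\chi(t)\chi(\rho))$. This function is nonnegative and vanishes near the origin. By homogeneity, the integral in the statement equals
$$\int_0^Ts^{np+2}I_p(s)\,ds,\qquad I_p(s)=\iint\Theta\,|H_n|^{p-1}H_n\,e^{is^2t-is\rho}\,dt\,d\rho .$$
On the support of $\Theta$, the function $|H_n|^{p-1}H_n$ is smooth if $n$ is even. If $n$ is odd, it is a smooth function times $|\rho|^p\operatorname{sgn}\rho$. Thus $I_p(s)$ is entire in $p$ for even $n$. For odd $n$ it is holomorphic in $\re p>-4$, except for at most a simple pole at $-2$. Integration by parts in $t$ shows that $I_p(s)$ decays rapidly as $s\to\infty$, locally uniformly in $p$ away from this pole. This proves the existence and analyticity of $\mathcal R_n$.

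Now expand $I_p(s)$ at $s=0$ using \eqref{gen}. We find that
$$\mathcal R_n(p)-\sum_{l=0}^n\frac{(-i)^l}{l!\,(np+3+l)}\iint\Theta\,|H_n|^{p-1}H_n\overline{H_l}$$
extends to $\re p>-1-4/n$, with no singularity other than the possible simple pole of $I_p$. Consider the term $l=n$ at $p=-1-3/n$. If $n\ne3$, the integral $\iint\Theta|H_n|^{p+1}$ is finite and positive there, so $\mathcal R_n$ has a simple pole. If $n=3$, this integral has itself a pole at $p=-2$, so $\mathcal R_n$ has a double pole. In both cases $\mathcal R_n\not\equiv0$.
\end{proof}

We define the countable set
$$\ZZZ=\big\{p\in(1,7/3):\ p\in\mathbb Q,\text{ or }\mathcal R_n(p)=0\text{ for some }n\ge2\big\},$$
and we assume from now on that $p\notin\ZZZ$.

\subsection{Scales}
Consider a sequence $(a_j)$ with $|a_j|\le e^{o(R)}$. After extraction, either $|a_j|\le e^{-c'R}$ for some $c'>0$, or $|a_j|=e^{o(R)}$. We call the sequence \emph{small} in the first case and \emph{large} in the second.

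Write $\phi=\sum_lc_lH_l$, where $c_l=\partial_\rho^l\phi(0,0)/l!$. Let $n$ be the least index such that $c_n$ is large. By Proposition \ref{P:tail}\eqref{i4}, $1\le n\le n_0$.

If $n=1$, the implicit function theorem gives a factorization
\begin{equation}\label{factor}
\phi=U(t,\rho)\big(\rho-X(t)-iY(t)\big)
\end{equation}
on a bidisc of radius $e^{-o(R)}$. Here $U,X,Y$ are bounded and holomorphic, $|U|\approx|c_1|$, $U(0,0)=c_1$, and $X,Y$ are real for real $t$ and vanish at $0$. Write $Y=\sum_ly_lt^l$. One of $y_1,\dots,y_{J_0}$ is large. Otherwise Proposition \ref{P:tail}\eqref{i4} would fail for $\ell=e^{-c'R}$ with $c'$ small. Let $J$ be the least index such that $y_J$ is large.

We use three small parameters $\delta_1$, $\sigma$ and $\delta$, chosen in this order and independent of $j$. Put
$$L=\delta_1R,\qquad\Lambda=e^{\delta R},\qquad\ell=\Lambda^{\sigma-1},\qquad\ell_0=\Lambda^{5\sigma-1}.$$
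The notation $\negl$ means $O(\Lambda^{-M})$ for every fixed $M$. Such a term absorbs any factor $e^{CR}$. Our model for the source is
$$\Phi(t,\rho)=\psi_1(t)\psi_2(\rho)e^{-2\gamma\rho}N(\phi).$$
The cutoffs have uniformly bounded derivatives. We take $\psi_1=1$ on $[-3,3]$ with support in $[-4,4]$, and $\psi_2=1$ on $[-\rho_0,L]$ with support in $[-\rho_0-1,L+1]$.

\subsection{The contribution of the zero}
Let $\psi_0=\chi(t/\ell_0^2)\chi(\rho/\ell_0)$. Put $m=np+3$ if $n\ge2$, and $m=2J(p+1)+2$ if $n=1$.

\begin{lemma}\label{L:local}
If $\sigma$ and $\delta$ are small enough, there are numbers $a_j$ with $|a_j|=\Lambda^{o(1)}$ such that
$$\widehat{\psi_0\Phi}(\xi)=a_j\,\xi^{-m}\big(1+o(1)\big)\qquad\text{uniformly for }\Lambda/4\le\xi\le4\Lambda .$$
\end{lemma}

\begin{proof}
\emph{Case $n\ge2$.} If $\delta$ is small, the coefficients $c_l$ with $l<n$ are $O(\ell_0^{n+1})$. On the support of $\psi_0$ we then have $\phi=c_nH_n+O(\ell_0^{n+1})$, and so $\Phi=N(c_n)N(H_n)+O(\ell_0^{np+1})$. Rescaling gives
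$$\widehat{\psi_0\Phi}(\xi)=N(c_n)\,\xi^{-m}\big(\mathcal R_n(p)+o(1)\big)+O(\ell_0^{m+1}).$$
Here $\mathcal R_n(p)\neq0$, and the last term is $O(\Lambda^{-m-1/2})$ if $\sigma$ is small.

\smallskip
\emph{Case $n=1$.} We use \eqref{factor} and the variable $s=\rho-X(t)$:
$$\widehat{\psi_0\Phi}(\xi)=\int e^{i\xi^2t}\int B(t,s)\,N\big(s-iY(t)\big)\,ds\,dt,\qquad B=\psi_0\,e^{-2\gamma\rho-i\xi\rho}N(U).$$
On the support of $B$ we have
\begin{gather*}
|X|+|Y|\le\Lambda^{o(1)}\ell_0^2,\qquad|\partial_t^lB|\le\Lambda^{o(1)}\ell_0^{-2l},\qquad|\partial_sB|\le\Lambda^{1+o(1)},\\
B(t,0)=\chi(t/\ell_0^2)N(c_1)\big(1+O(\Lambda^{-1/2})\big).
\end{gather*}
Let $d\in\{2,3\}$ be the integer with $p<d<p+1$. Taylor's formula in $y$ gives
$$N(s-iy)=\sum_{l=0}^dy^lN_l(s)+\mathcal N(s,y),\qquad|\mathcal N|\lesssim|y|^d|s|^{p-d}\min\Big(1,\frac{|y|}{|s|}\Big),$$
where $N_l$ is homogeneous of degree $p-l>-1$. The terms of the sum contribute $\negl$, by repeated integration by parts in $t$.

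By homogeneity and parity, $\int\mathcal N(s,y)\,ds=C_p\,y|y|^p$. The real part of $\mathcal N(s,1)$ is odd in $s$. Its imaginary part is
$$|s|^{2\gamma}-(1+s^2)^\gamma\quad\text{if }d=2,\qquad|s|^{2\gamma}+\gamma|s|^{2\gamma-2}-(1+s^2)^\gamma\quad\text{if }d=3 .$$
Each of these functions has constant sign, so $C_p\ne0$. Moreover
$$\int|B(t,s)-B(t,0)|\,|\mathcal N(s,Y)|\,ds\le\Lambda^{o(1)}|Y|^{p+1}\big(\Lambda|Y|\big)^{d-p}.$$
If $\delta$ is small, then $Y=y_Jt^J+O(\Lambda^{-1}\ell_0^{2J})$ on the support of $B$. Collecting these estimates,
$$\widehat{\psi_0\Phi}(\xi)=C_pN(c_1)\,y_J|y_J|^p\int\chi(t/\ell_0^2)e^{i\xi^2t}\,t^J|t|^{Jp}\,dt+O\big(\Lambda^{-(d-p)/3}\ell_0^m\big).$$
With $b=J(p+1)+1$, the last integral is
$$\xi^{-m}\,\Gamma(b)\big(e^{i\pi b/2}+(-1)^Je^{-i\pi b/2}+o(1)\big).$$
The constant is nonzero because $b$ is irrational. If $\sigma$ is small, the error term is smaller than the main term by a power of $\Lambda$.
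\end{proof}

\subsection{There are few other sources}
The function $\phi$ may have many other zeros, and they may be very degenerate. We show that nevertheless only a few points emit at frequency $\Lambda$.

For $b=(t_b,\rho_b)\in\ell^2\mathbb Z\times\ell\mathbb Z$, the \emph{box} $b$ is the set $\{|t-t_b|\le\ell^2,\ |\rho-\rho_b|\le\ell\}$. We consider only the $O(R\Lambda^3)$ boxes that meet the support of $\psi_1\psi_2$. An \emph{amplitude} on a box is a function $a$ supported in it, with $|\partial_t^l\partial_\rho^{l'}a|\lesssim\ell^{-2l-l'}$ for all $l,l'$.

\begin{lemma}\label{L:few}
There is a set $\mathcal B$ of at most $R^C$ boxes such that, for every amplitude $a$ on any other box,
$$\widehat{aN(\phi)}(\xi)=\negl\qquad\text{for }\Lambda/4\le|\xi|\le4\Lambda .$$
\end{lemma}

\begin{proof}
\emph{Step 1. Reduction to a polynomial.} Proposition \ref{P:tail}\eqref{i3} gives $|c_l|\le C^{l+1}/l!$. By \eqref{gen}, $|H_l|\le l!\,T^{-l}e^{T^2|t|+T|\rho|}$ for every $T>0$. Hence the polynomial solution $P=\sum_{l\le R^2}c_lH_l$ satisfies $\phi-P=\negl$ on all the boxes, and we may replace $\phi$ by $P$. Its leading coefficient in $\rho$ is constant, so
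$$P=\mathrm{const}\cdot\prod_\alpha\big(\rho-\zeta_\alpha(t)\big),$$
with at most $R^2$ factors.

\smallskip
\emph{Step 2. The motion of the roots.} Let $\mathcal F$ be the list consisting of the constants $\pm R$ and of the midpoints of all pairs of roots of $PP^*(t,\cdot)$, equal pairs included. It contains the roots, and for real $t$ it contains their real parts. The product
$$\prod_{f_1,f_2\in\mathcal F}(w-f_1+f_2)$$
is symmetric in the roots. So it is a polynomial in $(t,w)$ of degree at most $R^C$, monic in $w$. Write it as a power of $w$ times a polynomial $\mathcal P(t,w)$ with $\mathcal P(\cdot,0)\not\equiv0$. Put
$$\mathcal T=\{t\in\CC:\mathcal P(t,0)=0\},\qquad d(t)=\min\big(1,\operatorname{dist}(t,\mathcal T)\big).$$
The set $\mathcal T$ has at most $R^C$ points and is invariant under conjugation.

Outside $\mathcal T$, the number of coincidences in the list $\mathcal F$ is constant. So on any disc that avoids $\mathcal T$ the members of $\mathcal F$ are holomorphic, and each difference $f_1-f_2$ is identically zero or has no zero. A nonconstant difference is a root of $\mathcal P(t,\cdot)$, and hence takes each value at most $R^C$ times.

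A zero-free holomorphic function $f$ on the unit disc that takes each value at most $M$ times satisfies $|f'(0)|\le4M|f(0)|$ \cite[Theorem 5.1]{Ha}. Therefore
\begin{equation}\label{Hayman}
|f_1'-f_2'|\le R^Cd(t)^{-1}|f_1-f_2|\qquad(f_1,f_2\in\mathcal F).
\end{equation}
The equation $P_t=iP_{\rho\rho}$ excludes a root that is multiple for an open set of $t$. So the roots of $P$ are simple outside $\mathcal T$, and they satisfy the classical equations $\zeta_\alpha'=-2i\sum_{\beta\ne\alpha}(\zeta_\alpha-\zeta_\beta)^{-1}$, see \cite{Ca}. By \eqref{Hayman},
$$\sum_\alpha|\zeta_\alpha'|^2=-i\sum_{\alpha\ne\beta}\frac{\overline{\zeta_\alpha'-\zeta_\beta'}}{\zeta_\alpha-\zeta_\beta}\le\frac{R^C}{d(t)} .$$
Consequently
\begin{equation}\label{speed}
|f'(t)|\le R^Cd(t)^{-1/2}\qquad(f\in\mathcal F,\ t\in\CC\setminus\mathcal T).
\end{equation}

\smallskip
\emph{Step 3. Boxes on which $d(t)\ge\ell^2$.} Let $I(t)=\int aN(P)e^{-i\xi\rho}\,d\rho$. We claim that
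\begin{equation}\label{Ider}
|I^{(l)}(t)|\lesssim e^{CR}\big(R^C\Lambda^{2-\sigma}\big)^l\qquad\text{for every }l .
\end{equation}
Repeated integration by parts against $e^{i\xi^2t}$ then gives the conclusion for such a box.

Fix a real time $t_0$ of the box. For real $t$ near $t_0$, cut $[-R,R]$ at the real parts of the roots. This gives at most $R^2+1$ intervals $[f_1(t),f_2(t)]$, with $f_1,f_2\in\mathcal F$. On each of them substitute
$$\rho(t,s)=(1-s)f_1(t)+sf_2(t),\qquad0<s<1 .$$
Let $\zeta$ be a root of $PP^*$. At $t_0$, the numbers $f_1-\zeta$ and $f_2-\zeta$ lie in the same closed quadrant. So, at $t_0$,
$$(1-s)|f_1-\zeta|+s|f_2-\zeta|\le\sqrt2\,|\rho(t_0,s)-\zeta| .$$
By \eqref{Hayman} it follows that, on a complex disc $|t-t_0|\le R^{-C}\ell^2$,
$$\frac{\rho(t,s)-\zeta(t)}{\rho(t_0,s)-\zeta(t_0)}=1+O(R^{-2}).$$
Hence, for fixed $s$, the function $N(P)=P^{(p+1)/2}(P^*)^{(p-1)/2}$ evaluated at $(t,\rho(t,s))$ extends holomorphically to this disc. It is bounded there by a constant times its modulus at $t_0$, thus by $e^{CR}$. By Cauchy's estimates, each time derivative of this factor costs $R^C\ell^{-2}$.

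By \eqref{speed} and Cauchy's estimates, $|\partial_t^l\rho|\lesssim R^C\ell^{-1}(R^C\ell^{-2})^{l-1}$ for $l\ge1$. So each time derivative of $(f_2-f_1)\,ae^{-i\xi\rho}$ costs at most $R^C\Lambda/\ell=R^C\Lambda^{2-\sigma}$. This proves \eqref{Ider}.

\smallskip
\emph{Step 4. The other boxes.} They correspond to at most $R^C$ values of $t_b$. By \eqref{speed}, each root moves a distance at most $R^C\ell$ while $|t-t_b|\le\ell^2$. So for each such $t_b$, all but $R^C$ boxes satisfy $|\rho-\zeta_\alpha(t)|\ge\ell$ for every $\alpha$. On these boxes each $\rho$-derivative of $aN(P)$ costs $R^C/\ell=R^C\Lambda^{1-\sigma}$, and we integrate by parts against $e^{-i\xi\rho}$. The remaining boxes form $\mathcal B$.
\end{proof}

\subsection{Choice of the frequency}
Consider the pairs $(T,Z)$ of one of the forms
$$(t_b,\rho_b),\qquad(t_{b'}-t_b,\ 2R+\rho_b+\rho_{b'}),\qquad b,b'\in\mathcal B .$$
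There are at most $R^C$ of them. For each pair, the inequality
\begin{equation}\label{generic}
|2\xi_0T-Z|\ge\Lambda^{-\sigma/2}\big(\Lambda|T|+|Z|\big)
\end{equation}
fails only on a set of $\xi_0\in[\Lambda,2\Lambda]$ of measure $O(\Lambda^{1-\sigma/2})$. We fix $\xi_0\in[\Lambda,2\Lambda]$ such that \eqref{generic} holds for all the pairs.

For fixed $l=0,1,2,\dots$, put
$$\eta_l(\xi)=\chi\Big(\frac{\xi-\xi_0}{2^l\Lambda^{1-\sigma}}\Big),\qquad\eta_l^\pm(\tau)=\mathbf 1_{\pm\tau>0}\,\eta_l\big(\sqrt{|\tau|}\big),\qquad I_l=[-2+2^{-l},\,2-2^{-l}].$$
The waves emitted by $\Phi$ in the two directions, in this frequency band, are described by
\begin{equation}\label{Phipm}
\Phi_l^\pm(t)=\int\big(\eta_l^-e^{\pm i\xi(R+\rho)}\Phi(\rho)\big)(t)\,d\rho=\frac1\pi\int\eta_l(\xi)\,e^{-i\xi^2t\pm i\xi R}\,\widehat\Phi(\mp\xi)\,\xi\,d\xi .
\end{equation}

\begin{prop}\label{P:emit}
For each $l$, on $[-2,2]$,
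\begin{equation}\label{disjoint}
|\Phi_l^+|+|\Phi_l^-|\le|\Phi_l^+-\Phi_l^-|+\negl .
\end{equation}
Moreover
\begin{equation}\label{lower}
\|\Phi_1^-\|_{L^2(I_1)}\gtrsim\Lambda^{-m-1}.
\end{equation}
\end{prop}

\begin{proof}
Decompose $\Phi$ by a partition of unity made of amplitudes on the boxes. By Lemma \ref{L:few}, only the boxes of $\mathcal B$ matter.

The contribution of a box $b$ to $\Phi_l^\pm(t)$ is a superposition of integrals in $\xi$ with phase $-\xi^2(t-t')\pm\xi(R+\rho')$, where $(t',\rho')$ lies in the box. By nonstationary phase it is $\negl$ unless
$$|2\xi_0(t-t_b)\mp(R+\rho_b)|\le\Lambda^{-2\sigma/3}.$$
By \eqref{generic}, this cannot hold at the same time $t$ for a box $b$ with the upper sign and a box $b'$ with the lower sign. So at each time one of $\Phi_l^+$, $\Phi_l^-$ is $\negl$. This proves \eqref{disjoint}.

Next consider $\mathcal I=\int\eta_0(\xi)\widehat\Phi(\xi)\xi\,d\xi$. Let $b\in\mathcal B$ meet the support of $1-\psi_0$. Then $d_b=\Lambda|t_b|+|\rho_b|\ge\ell_0/2$. For $(t,\rho)$ in this box and $\xi$ in the support of $\eta_0$, \eqref{generic} gives
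$$|2\xi t-\rho|\gtrsim\Lambda^{-\sigma/2}d_b\gtrsim\Lambda^{4\sigma-1},\qquad|t|\lesssim d_b/\Lambda .$$
Each integration by parts in $\xi$ thus gains a factor $\Lambda^{-3\sigma}$. So $(1-\psi_0)\Phi$ contributes $\negl$ to $\mathcal I$, and Lemma \ref{L:local} gives $|\mathcal I|\ge\Lambda^{-m}$.

On the other hand, $\mathcal I=\pi\,(\eta_0^-e^{i\xi R}\Phi_1^-)(0)$. The kernel of $\eta_0^-e^{i\xi R}$ is $O(\Lambda)$ in $L^2$, and $\negl$ in $L^1(|t|\ge1)$. This proves \eqref{lower}.
\end{proof}

\section{The rigidity argument}\label{S:rigid}

We return to the nonlinear solution $v$ and show that \eqref{lower} is incompatible with \eqref{NR}. The natural size of $F(v)$ near $r=R$ is
$$\fa=2^{2\gamma}e^{-(2\gamma+pk)R}.$$
In this section, the exponent $c$ in an error term $e^{-cR}$ may depend on $\delta_1$. It does not depend on $\sigma$ or $\delta$, provided these are small enough. The constant $C$ in $e^{CL}$ depends on none of the three parameters.

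\subsection{The outer region}
Write $r=R+\rho$. By Proposition \ref{P:tail}\eqref{i1}, for all times,
\begin{equation}\label{outer1}
|F(v)|\lesssim\fa\,e^{CL}\quad(-L\le\rho\le0),\qquad|F(v)|\lesssim\fa\,e^{-\gamma\rho}\quad(\rho\ge0).
\end{equation}
If $\delta_1$ is small, Proposition \ref{P:tail}\eqref{i2} and \eqref{outer1} give
\begin{equation}\label{outer2}
F(v)=\fa\big(\Phi+\widetilde\Phi+O(e^{-cR})\big)\qquad(|t|\le3,\ -L\le\rho\le L+1),
\end{equation}
where $\widetilde\Phi=\mathbf 1_{\rho<0}(1-\psi_2)e^{-2\gamma\rho}N(\phi)$. On the support of $\widetilde\Phi$, Proposition \ref{P:tail}\eqref{i3} and Bernstein's inequality give $|\partial_t^l\phi|\lesssim|\phi|$. Hence
\begin{equation}\label{outer3}
|\partial_t^l\widetilde\Phi|\lesssim e^{CL}\qquad\text{for every }l .
\end{equation}

\subsection{The inner region}
For $0<r\le R-L$ the solution is close to $e^{i\theta}q$, which does not vanish. So the nonlinearity acts almost linearly on high frequencies. Define
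$$\mathsf F_l=\sum_\pm\int_0^{R-L}\|\eta_l^\pm F(v)(r)\|_{L^2(I_l)}\,dr,\qquad\mathsf V_l=\sum_\pm\sup_{r\le R-L}\|\eta_l^\pm v(r)\|_{L^2(I_l)}.$$

\begin{lemma}\label{L:inner}
If $\delta_1$ and $\delta$ are small, then $\mathsf F_l\lesssim\mathsf V_{l+1}+\fa e^{-cR}$ for every $l$.
\end{lemma}

\begin{proof}
\emph{Step 1. The low frequency part does not vanish.} For $\Lambda^{1/2}\le\Omega\le\Lambda$, put $v_\Omega=\chi(D/\Omega)v$ and $z_\Omega=\chi(D/\Omega)z$. By Proposition \ref{P:tail}\eqref{i1}, $|z_\Omega|\lesssim e^{-cL}q$ for $1\le r\le R-L$. For $r\le1$, the equation gives $|\partial_r^2z_\Omega|\lesssim\eps(\Omega+W)$. Since $z_\Omega(0)=0$ and $|z_\Omega(1)|\lesssim\eps$, we get $|z_\Omega|\lesssim\Lambda\eps r$ there. This is $o(q)$ if $\delta$ is small. Also $\chi(D/\Omega)e^{i\theta}=e^{i\theta}+O(1/\Omega)$.

Thus $|v_\Omega|\approx q$ for all $t$ and all $r\le R-L$. By Bernstein's inequality and the chain rule,
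\begin{equation}\label{smooth}
|\partial_t^lF(v_\Omega)|+|\partial_t^lF'(v_\Omega)|\lesssim\Omega^lW\qquad(r\le R-L),
\end{equation}
where $F'$ is the real differential of $F$.

\smallskip
\emph{Step 2. The high frequency part is small.} Let $a(\Omega)=\sup_{t,r}|v-v_\Omega|/\la r\ra$. Fix an integer $M$, and let $\Omega'=\Lambda^{-1/(2M)}\Omega\ge\Lambda^{1/2}$. By \eqref{rep},
$$v(r)-v_\Omega(r)=\int_0^\infty\big(1-\chi(D/\Omega)\big)G(r,s)F(v)(s)\,ds .$$
For $s\ge R-L$ we use \eqref{outer1}. For $s\le R-L$ we write $F(v)=F(v_{\Omega'})+O(W|v-v_{\Omega'}|)$. By \eqref{smooth}, the term $F(v_{\Omega'})$ contributes $\negl$. So \eqref{M1} gives
$$a(\Omega)\lesssim\Lambda^{-1/8}a(\Omega')+\fa e^{CL}.$$
We iterate this $M$ times, starting from $a(\Lambda^{1/2})\lesssim1$. If $M$ is large, we obtain
\begin{equation}\label{high}
|v-v_\Lambda|\lesssim\fa e^{CL}\la r\ra .
\end{equation}

\smallskip
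\emph{Step 3. Linearization.} Let $\alpha=\min(2\gamma,\frac12)$. Since $N'$ is locally H\"older continuous of order $\alpha$ and homogeneous of degree $2\gamma$,
$$F(v)=F(v_\Lambda)+F'(v_\Lambda)(v-v_\Lambda)+O\big((1+r^{-\gamma-1/4})e^{-2\gamma r}|v-v_\Lambda|^{1+\alpha}\big).$$
By \eqref{high}, the remainder is $O((\fa e^{CL})^{1+\alpha})$ in $L^1_rL^\infty_t$. This is $O(\fa e^{-cR})$ if $\delta_1$ is small.

Now apply $\eta_l^\pm$. By \eqref{smooth}, the first term contributes $\negl$. The second has the form $A_1(v-v_\Lambda)+A_2\overline{(v-v_\Lambda)}$. By \eqref{smooth}, we may cut $A_1$ and $A_2$ to the frequencies $|\tau|\lesssim\Lambda^{3/2}$, with an error $\negl W$. This is much narrower than the width $\Lambda^{2-\sigma}$ of the bands. So we may replace $v-v_\Lambda$ by $(\eta_{l+1}^++\eta_{l+1}^-)v$. Finally, the kernel of $\eta_l^\pm$ is bounded in $L^1$, and it is $\negl$ in $L^1(|t|\ge\Lambda^{-1/2})$. Since $W\in L^1$, the lemma follows.
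\end{proof}

\subsection{End of the proof of Theorem \ref{T:rigid}}
Put $\mathsf E_l=\fa\sum_\pm\|\Phi_l^\pm\|_{L^2(I_l)}$. Lemma \ref{L:rep}, applied to $v$, gives
\begin{align}
\label{e1}0&=\int_0^\infty\eta_l^-\sin(\xi s)F(v)(s)\,ds,\\
\label{e2}\eta_l^-v(r)&=-\int_r^\infty\eta_l^-\,\frac{\sin\xi(s-r)}\xi F(v)(s)\,ds,\\
\label{e3}\eta_l^+v(r)&=\int_0^\infty\eta_l^+G(r,s)F(v)(s)\,ds .
\end{align}
We take $r\le R-L$. The multiplier in \eqref{e1} is $O(1)$, and those in \eqref{e2} and \eqref{e3} are $O(\Lambda^{-1})$. For $s\le2R$, their kernels are $\negl$ in $L^1(|t|\ge\Lambda^{-1/2})$, by nonstationary phase. So each such multiplier $a$ satisfies
\begin{equation}\label{pseudo}
\|af\|_{L^2(I_l)}\lesssim\|a\|_{L^\infty}\|f\|_{L^2(I_{l+1})}+\negl\|f\|_{L^\infty},
\end{equation}
and we may replace $f$ by $\eta_{l+1}^\pm f$ on the right. The same holds for $\eta_l^-\xi^{-1}e^{\pm i\xi r}$.

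In the three integrals we may replace $F(v)\mathbf 1_{s\ge R-L}$ by $\fa\,\Phi(t,s-R)$, with an error $O(\fa e^{-cR})$ in $L^2(I_l)$. For $s\le R+L+1$ this follows from \eqref{outer2}, \eqref{outer3} and \eqref{pseudo}. For larger $s$ it follows from \eqref{outer1}, because the multipliers have norm $O(\Lambda\la s\ra)$ in $\AAA$ and $\delta$ is small compared with $\delta_1$.

The contribution of $\Phi$ to \eqref{e1} is $\frac{\fa}{2i}(\Phi_l^+-\Phi_l^-)$. By \eqref{disjoint} and \eqref{pseudo},
\begin{equation}\label{Ebound}
\mathsf E_l\lesssim\mathsf F_{l+1}+\fa e^{-cR}.
\end{equation}
Its contribution to \eqref{e2} is
$$-\frac{\fa}{2i}\,\eta_l^-\xi^{-1}\big(e^{-i\xi r}\Phi_{l+1}^+-e^{i\xi r}\Phi_{l+1}^-\big).$$
Its contribution to \eqref{e3} is $\negl$, since $\|\eta_l^+G(r,s)\|_\AAA\lesssim e^{-\Lambda|r-s|/2}$ and $s-r\ge L/2$ on the support of $\Phi$. Therefore
\begin{equation}\label{Vbound}
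\mathsf V_l\lesssim\Lambda^{-1}(\mathsf F_{l+1}+\mathsf E_{l+1})+\fa e^{-cR}.
\end{equation}
Combining Lemma \ref{L:inner}, \eqref{Ebound} and \eqref{Vbound}, we obtain
$$\mathsf F_l\lesssim\Lambda^{-1}(\mathsf F_{l+2}+\mathsf F_{l+3})+\fa e^{-cR}.$$
Since $\mathsf F_l\lesssim1$ for each $l$, a number of iterations independent of $j$ gives $\mathsf F_2\lesssim\fa e^{-cR}$. By \eqref{lower} and \eqref{Ebound},
$$e^{-\delta(m+1)R}=\Lambda^{-m-1}\lesssim\|\Phi_1^-\|_{L^2(I_1)}\lesssim e^{-cR}.$$
Neither $m$ nor $c$ depends on $\delta$. If $\delta(m+1)<c$, this is a contradiction as $R\to\infty$. \qed

\section{Convergence to a ground state}\label{S:conv}

\subsection{Solutions that stay close to a ground state}

\begin{prop}\label{P:conv}
Let $p\notin\ZZZ$ and let $\omega_0$ be regular. Let $v$ be a solution of \eqref{eq:v} such that
$$\sup_{t\ge0}\inf_\theta\|v(t)-e^{i\theta}q_{\omega_0}\|_{H^1}\le\delta_2 .$$
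If $\delta_2$ is small enough, there exist $v_+\in H^1_0$, $\omega_+=\omega_0+O(\delta_2)$ and a $C^1$ function $\theta$, with $\theta'(t)\to\omega_+$, such that
$$\lim_{t\to+\infty}\|v(t)-e^{i\theta(t)}q_{\omega_+}-S(t)v_+\|_{\dot H^1}=0 .$$
\end{prop}

\begin{proof}
\emph{Step 1. Limit solutions.} For $\varphi\in C_c^\infty(0,\infty)$ and $T\in\RR$, \eqref{kernel} gives
\begin{equation}\label{weak}
\Big|\frac d{dt}\la v(t),S(t-T)\varphi\ra\Big|=\big|\la F(v(t)),S(t-T)\varphi\ra\big|\lesssim\la t-T\ra^{-3/2}.
\end{equation}
Taking $T=0$, we see that $S(-t)v(t)$ has a weak limit $v_+\in H^1_0$ as $t\to+\infty$.

Let $t_j\to+\infty$. After extraction, $v(t_j+\cdot)$ converges to a solution $v_\infty\in L^\infty(\RR,H^1_0)$, locally uniformly and weakly in $H^1_0$ at each time. Take $T=t_j$ in \eqref{weak}. Integrate over $(t_j+t,\infty)$ if $t>0$, and over $(0,t_j+t)$ if $t<0$. Since $S(-t_j)\varphi\rightharpoonup0$, we obtain
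$$|\la v_\infty(t),S(t)\varphi\ra|\lesssim|t|^{-1/2}.$$
So $v_\infty$ is nonradiative. By Theorem \ref{T:rigid}, $v_\infty=e^{i(\theta_0+\omega t)}q_\omega$. The identity $\omega\int q^2=\int(F(q)q-q'^2)$ shows that $\omega=\omega_0+O(\delta_2)$.

\smallskip
\emph{Step 2. Strong convergence.} Put
\begin{gather*}
d_j=v(t_j)-S(t_j)v_+-v_\infty(0),\qquad b_j=v(0)-v_+-v_\infty(-t_j),\\
f_j(t)=F(v(t_j+t))-F(v_\infty(t)).
\end{gather*}
Duhamel's formula gives
$$d_j=-i\int_0^\infty S(-t)f_j(t)\,dt=S(t_j)b_j+i\int_{-t_j}^0S(-t)f_j(t)\,dt,$$
where the first integral converges weakly. The sequence $(b_j)$ is precompact in $H^1_0$, and $S(-t_j)d_j\rightharpoonup0$. Hence
$$\|d_j\|_{\dot H^1}^2\le o(1)+\sum_K\int_{-t_j}^0\int_0^\infty\big|\la\Pi_KS(t'-t)f_j(t),f_j(t')\ra_{\dot H^1}\big|\,dt'\,dt .$$
By \eqref{DD} with $\alpha=\frac14$, the integrand is at most $CK^{3/2}(1+K|t-t'|)^{-5/2}$. This bound is integrable on $\{t<0<t'\}$, and the integrals are summable in $K$. By \eqref{DD} with $\alpha=0$, the integrand tends to $0$ pointwise, since $\|f_j(t)\|_{(0)}\to0$. So $\|d_j\|_{\dot H^1}\to0$.

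\smallskip
\emph{Step 3. Uniqueness of the frequency.} The potential energy of $v(t_j)$ converges to that of $q_\omega$, by dominated convergence. Since $S(t_j)v_+\rightharpoonup0$, Step 2 gives
$$E(v)=E(q_\omega)+\tfrac12\|v_+\|_{\dot H^1}^2 .$$
By \eqref{dE}, $\omega\mapsto E(q_\omega)$ is injective near $\omega_0$. So $\omega=\omega_+$ does not depend on the sequence $(t_j)$.

Let $\theta(t)$ be a continuous argument of $\int v(t)q_{\omega_+}$. Along any sequence as above we have $e^{i\theta(t_j)}\to e^{i\theta_0}$. This proves the convergence, and \eqref{theta} shows that $\theta'\to\omega_+$.
\end{proof}

In the original variables, the conclusion of Proposition \ref{P:conv} is \eqref{resolution}, with $\lambda_+=1-\omega_+$, $u_+=v_+/\sinh r$ and phase $\theta(t)-t$.

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{T:stab}]
The operator $L_+$ has one negative eigenvalue and no kernel. The operator $L_-$ is nonnegative, with kernel spanned by $q$. Both have essential spectrum $[\omega,\infty)$. As $\MMM'(\lambda_0)<0$, the stability theorem of \cite{GSS} shows that $Q_{\lambda_0}$ is orbitally stable in $H^1_{rad}$. So Proposition \ref{P:conv} applies, with $\delta_2\to0$ as $u_0\to Q_{\lambda_0}$.
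\end{proof}

\begin{proof}[Proof of Theorem \ref{T:res}]
For $\alpha>\alpha_0$, let $\mathcal L_\alpha$ be the set of $\lambda$ such that $Q_\lambda$ is a minimizer for $e(\alpha)$. It is compact by Theorem \ref{T:known}(3). By Sard's theorem, for almost every $\alpha$,
\begin{equation}\label{good}
\MMM'\ne0\quad\text{on }\mathcal L_\alpha .
\end{equation}
This also holds for all large $\alpha$. Indeed, testing with multiples of a fixed function shows that $e(\alpha)/\alpha^2\to-\infty$, while \eqref{ell} gives $E(Q_\lambda)\ge\frac12(\lambda-1)\MMM(\lambda)$. So $\sup\mathcal L_\alpha\to-\infty$, and Theorem \ref{T:known}(2) applies.

Under \eqref{good}, the set $\mathcal L_\alpha$ is finite. We conclude by the argument of Cazenave and Lions \cite{CL}. By the conservation laws and the compactness of radial minimizing sequences, $u(t)$ stays for all times in any prescribed neighborhood of $\{e^{i\theta}Q_\lambda:\theta\in\RR,\ \lambda\in\mathcal L_\alpha\}$, provided $\eta$ is small. By continuity in time, it stays close to one of these finitely many orbits. Proposition \ref{P:conv} completes the proof.
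\end{proof}

\end{document}
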